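\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\g}{\mathfrak g}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fz}{\mathfrak z}
\newcommand{\ft}{\mathfrak t}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Bun}{\operatorname{Bun}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Sp}{\operatorname{Sp}}
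\renewcommand{\phi}{\varphi}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1:}}

\begin{document}

\begin{center}
{\LARGE\bf Hyperk\"ahler subvarieties of the Hitchin system of a general curve
and mirrors of holomorphic Lagrangian subvarieties\\[4mm]}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small \hspace{0.05\linewidth}
\begin{minipage}[t]{0.85\linewidth}
{\bf Abstract.}
Let $M$ be the moduli space of $G$-Higgs bundles on a very general curve of
genus $g\geq 2\dim G+2$, with $G$ semisimple. We classify the $\C^*$-invariant
hyperk\"ahler subvarieties (BBB branes) of $M$ which meet a smooth Hitchin
fiber. They all come from subgroups of $G$, and they are exactly the
subintegrable systems with equidimensional fibers. For $\SL_n$ this determines
which $\C^*$-invariant Lagrangian subvarieties meeting a smooth fiber have a
Fourier--Mukai transform with hyperk\"ahler support, as Kapustin--Witten
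duality suggests they should. We construct one in rank six which does not.
For reductive $G$, and with no condition on the fibers, we also classify the
subvarieties of the character variety which are BBB branes for a set of complex
structures of positive measure.
\end{minipage}
}

\section{Introduction}

Our starting point is the approach of Kapustin and Witten \cite{KW} to the
geometric Langlands program. The moduli spaces of Higgs bundles for two
Langlands dual groups are hyperk\"ahler, and they are fibered over a common base
in dual abelian varieties. The duality is expected to send branes of type BAA,
which live on holomorphic Lagrangian subvarieties, to branes of type BBB, which
live on hyperk\"ahler subvarieties. On the smooth fibers it should act as the
Fourier--Mukai transform.

Hitchin worked out what this requires of a $\C^*$-invariant Lagrangian
subvariety $Z$, and Kamenova and Verbitsky \cite{KV} extended his theorem to all
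K\"ahler Lagrangian fibrations. If $Z$ meets a smooth fiber, it is generically
fibered in tori over a special K\"ahler subvariety of the base. The annihilators
of these tori sweep out a symplectic subvariety $\check Z$, the support of the
Fourier--Mukai transform. This subvariety is hyperk\"ahler for the semi-flat
metric; see also \cite{Sisak}. The duality, however, concerns Hitchin's metric.
Two questions therefore remain. What are the hyperk\"ahler subvarieties for
Hitchin's metric? For which $Z$ is $\check Z$ one of them?

Subgroups and maps of curves give many examples. In rank two, Hitchin
\cite{Hcrit} showed that the largest critical locus of the fibration is not
hyperk\"ahler, while the smallest one is. In rank one there is Simpson's
classification \cite{Srank1}, and Budur and Wang \cite{BW} discuss the
corresponding problem in higher rank. In the compact setting, Verbitsky
\cite{V} classified the trianalytic subvarieties of a generic deformation of the
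Hilbert scheme of a K3 surface. We know of no earlier classification for Higgs
bundles with a non-abelian structure group.

Write $M_G$ for the moduli space and $h$ for the Hitchin map. In this paper a
{\bf BBB brane} is an irreducible $\C^*$-invariant subvariety of $M_G$ which is
also complex analytic in the character variety. The other terms are defined in
Section \ref{sec:prelim}. The main result is as follows.

\begin{theorem}\label{thm:main}
Let $G$ be a connected semisimple group and $C$ a very general curve of genus
$g\geq 2\dim G+2$. Let $X\subset M_G$ be an irreducible closed $\C^*$-invariant
subvariety which meets a smooth fiber of $h$. The following are equivalent.
\begin{enumerate}
\item[(a)] $X$ is a BBB brane.
\item[(b)] $X$ is a subintegrable system, and
$\dim (X\cap h^{-1}(0))\leq\frac12\dim X$.
\item[(c)] $X$ is the image of an irreducible component of $M_L$, for a
semisimple, possibly disconnected, subgroup $L\subset G$.
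\end{enumerate}
For $G=\SL_n$ these conditions hold if and only if $X=M_{\SL_n}$, or $n$ is even
and $X=\ell\otimes M_{\Sp_n}$ for an $n$-torsion line bundle $\ell$.
\end{theorem}

This gives an algebraic answer to the second question.

\begin{corollary}\label{cor:lagr}
Let $C$ be a very general curve of genus $g\geq 2n^2$, and let
$Z\subset M_{\SL_n}$ be an irreducible $\C^*$-invariant Lagrangian subvariety
meeting a smooth fiber. Then $\check Z$ is a BBB brane if and only if $h(Z)$ is
the Hitchin base of $\SL_n$ or, for even $n$, of $\Sp_n$.
\end{corollary}

The condition on $h(Z)$ can fail. In Section \ref{sec:examples} we construct,
on every curve of genus at least $72$, a Lagrangian subvariety of $M_{\SL_6}$ for
which $\check Z$ is not a BBB brane.

The second theorem covers branes lying over the discriminant as well. Its
hypothesis is natural from the point of view of \cite{KW}, where the theory is
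topological along the curve.

\begin{theorem}\label{thm:betti}
Let $G$ be a connected reductive group, $\Sigma$ a closed oriented surface of
genus $g\geq 2\dim G+2$, and $X$ an irreducible closed algebraic subvariety of
$\Hom(\pi_1\Sigma,G)/\!/G$. Suppose that the set of points of Teichm\"uller space
for which $X$ is a BBB brane does not have measure zero. Then there are a
reductive subgroup $L\subset G$ and a connected normal algebraic subgroup
$H\subset L$ such that $X$ is the image of an irreducible component of the fiber
of $M_L\to M_{L/H}$ over a unitary representation.
\end{theorem}

In particular, on almost every curve, all BBB branes which are defined over
$\overline\Q$ in the character variety have this form. This is a non-abelian
counterpart of the simplicity of the Jacobian of a very general curve. When $X$
is a point, it is a case of the theorem of Landesman and Litt \cite{LL} on
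variations of Hodge structure of low rank.

Both proofs use the same mechanism. Deforming the curve forces $X$ to be
invariant under the Hamiltonian flows of the quadratic Hitchin functions. These
flows are known to be the non-abelian version of the Kodaira--Spencer map
\cite{Chen,LamLitt}. We show that an invariant subvariety lies generically in the
cotangent bundle of the moduli space of stable bundles. There, invariance says
that the fibers of $X$ are orthogonal, at each point of the curve, to the
conormal spaces of its base. This splits the adjoint bundle, and the splitting
produces the subgroup. The Clifford-type estimate and the global generation
argument used along the way are due to Landesman, Litt and Sawin \cite{LL,LLS}.

We treat only the supports of branes, and we do not claim that the genus bound is
sharp. We do not classify the branes which lie over the discriminant and
fail the hypothesis of Theorem \ref{thm:betti}. Nor do we list all the possible
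images $h(Z)$, except in rank two (Corollary \ref{cor:ranktwo}).

\section{Branes and subintegrable systems}\label{sec:prelim}

\subsection{The moduli space of Higgs bundles}

Let $C$ be a curve of genus $g\geq2$, with canonical bundle $K$ and fundamental
group $\Gamma$. Let $G$ be a connected complex reductive group. Fix an invariant
symmetric form $\langle\ ,\ \rangle$ on $\g$ which is real and definite on a
compact form. We write $R_E$ for the vector bundle associated with a principal
bundle $E$ and a representation $R$ of its structure or monodromy group.

We recall standard facts from \cite{Hself,Hint,Shiggs,Smoduli}. Let $M_G$ be the
moduli space of semistable $G$-Higgs bundles $(E,\phi)$ with vanishing rational
characteristic classes. It is homeomorphic to $\Hom(\Gamma,G)/\!/G$. It therefore
has two complex structures, the Dolbeault structure $I$ and the Betti structure
$J$. Unless we say otherwise, ``subvariety'' refers to $I$. The group $\C^*$ acts
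by scaling $\phi$. The same holds for disconnected reductive groups.
Homomorphisms induce maps which respect both structures and the action, and an
inclusion $L\subset G$ induces a finite map $M_L\to M_G$.

The stable locus $M^s\subset M_G$ consists of the irreducible representations. It
is a hyperk\"ahler orbifold, and all local statements about it refer to orbifold
charts. Let $M^{sm}\subset M^s$ be the manifold of Higgs bundles whose
automorphism group is the center of $G$. The stable bundles with $\phi=0$ form a
suborbifold $\Bun\subset M^s$, which consists of the irreducible unitary
representations \cite{R}. Its cotangent bundle is open in $M^s$.

The holomorphic symplectic form is $\sigma=d\theta$. Here
$\theta(\dot E,\dot\phi)=\int_C\langle\phi,\dot E\rangle$ is the Liouville form,
which has weight one for $\C^*$. The K\"ahler form $\omega_I$ is a constant
multiple of the real part of Goldman's form \cite{Go}, so it does not depend on
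the complex structure of $C$.

Let $p_i$ be homogeneous generators, of degrees $d_i$, of the invariant
polynomials on $\g$. They define the proper {\bf Hitchin map}
$h:M_G\to B=\bigoplus_i H^0(K^{d_i})$. Every subvariety of $h^{-1}(0)\cap M^s$ is
isotropic \cite{Gi}.

\begin{definition}
For $\mu\in H^1(C,K^{-1})$ put $Q_\mu=\frac12\int_C\mu\langle\phi,\phi\rangle$.
Let $\xi_\mu$ be its Hamiltonian vector field with respect to $\sigma$. With a
suitable sign convention, $\xi_\mu$ is the deformation
$(\bar\partial_E+\varepsilon\mu\phi,\ \phi)$. An irreducible subvariety meeting
$M^s$ is {\bf $Q$-invariant} if every $\xi_\mu$ is tangent to it at its general
point.
\end{definition}

The circle $S^1\subset\C^*$ acts with $\omega_I$-Hamiltonian a constant multiple
of $\mathcal E=\|\phi\|^2$. Up to a constant, $\mathcal E$ is the energy of the
equivariant harmonic map. It is a smooth function of the irreducible
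representation and of the point of Teichm\"uller space. Its derivative in the
direction $\mu$ is a non-zero constant multiple of $\operatorname{Re}Q_\mu$
\cite{We}.

\subsection{BBB branes}

\begin{definition}
A {\bf BBB brane}, or simply a {\bf brane}, is an irreducible closed
$\C^*$-invariant subvariety $X\subset M_G$ which is complex analytic with respect
to $J$. We write $X^\circ$ for the set of smooth points of $X\cap M^s$.
\end{definition}

\begin{remark}\label{rem:components}
A point of a complex analytic set is smooth if and only if the set is a smooth
real submanifold near it \cite[\S2]{Mi}. So $X^\circ$ is the same for $I$ and for
$J$, and its tangent spaces are quaternionic. The irreducible components of an
analytic space are the closures of the connected components of the locus where it
is a topological manifold. So they too are the same for $I$ and for $J$. In
particular:
\begin{itemize}
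\item the components of $X\setminus X^\circ$ are branes;
\item for reductive $L\subset G$, the components of the preimage of a brane in
$M_L$ are branes, and the image of a component of $M_L$ is a brane.
\end{itemize}
Every point of $M_G$ comes from a stable point for some Levi subgroup. Hence
every brane is the image of a brane meeting the stable locus of a Levi subgroup.
\end{remark}

\begin{claim}\label{cl:nilp}
Every brane $X$ satisfies $\dim(X\cap h^{-1}(0))\leq\frac12\dim X$.
\end{claim}

\begin{proof}
Use induction on $\dim X$. After passing to a Levi subgroup we may assume that
$X^\circ$ is non-empty. The set $X^\circ\cap h^{-1}(0)$ is isotropic in the
symplectic orbifold $X^\circ$, and $X\setminus X^\circ$ is a finite union of
smaller branes.
\end{proof}

\subsection{Subintegrable systems and Lagrangian subvarieties}

In this subsection $G$ is semisimple, and $h$ is restricted to one connected
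component of $M_G$. A fiber of $h$ is {\bf smooth} if it lies in $M^{sm}$ and $h$
is a submersion along it. For $\SL_n$ this means that the spectral curve is
smooth. The components of a smooth fiber are Lagrangian torsors under abelian
varieties, with Lie algebra $B^*$.

On $C\times M^{sm}$ there is a universal adjoint bundle. Reduce it to a compact
form, let $R$ be the curvature of the Chern connection, and put
$\Theta=\int_C\langle R\wedge R\rangle$. The class $[\Theta]$ is a multiple of a
rational class. Computing it with the family of flat connections gives a multiple
of Goldman's form, whose imaginary part is exact. So $[\omega_I]$ is a non-zero
multiple of $[\Theta]$. We use this class to polarize the smooth fibers.

\begin{claim}\label{cl:regular}
If $(E,\phi)$ lies on a smooth fiber, then the centralizer of $\phi$ in $\ad E$ is
isomorphic to $\bigoplus_i K^{1-d_i}$.
\end{claim}

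\begin{proof}
The map $dh$ is onto and each $K^{d_i}$ is globally generated. So the $dp_i$ are
linearly independent at $\phi(x)$ for every $x\in C$. By Kostant's theorem
\cite{Ko}, $\phi(x)$ is regular and the gradients of the $p_i$ form a basis of its
centralizer.
\end{proof}

\begin{definition}
Let $Y\subset B$ be an irreducible closed $\C^*$-invariant subvariety whose
general point $y$ has a smooth fiber. We call $Y$ {\bf special} if the annihilator
of $T_yY$ in $B^*$ is the Lie algebra of an abelian subvariety $A'_y$ of the
fiber. Let $A_y$ be the complementary abelian subvariety with respect to
$\Theta$. A {\bf subintegrable system} is an irreducible closed $\C^*$-invariant
subvariety $X\subset M_G$ such that $Y=h(X)$ is special and the general fiber of
$X\to Y$ is a finite union of translates of $A_y$.
\end{definition}

The form $\sigma$ pairs $\operatorname{Lie}A_y$ perfectly with $T_yY$. Thus a
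subintegrable system has dimension $2\dim Y$, and $\sigma$ is non-degenerate at
its general point. Also
\begin{equation}\label{eq:theta}
\theta|_{A'_y}=0 ,
\end{equation}
because on a fiber $\theta$ is, up to sign, the pairing with the generator of the
$\C^*$-action on $B$, and this generator is tangent to $Y$.

\begin{theorem}[Hitchin; Kamenova--Verbitsky \cite{KV}]
Let $Z\subset M_G$ be an irreducible $\C^*$-invariant Lagrangian subvariety
meeting a smooth fiber. Then $Y=h(Z)$ is special, and the general fiber of
$Z\to Y$ is a finite union of translates of $A'_y$.
\end{theorem}

\begin{definition}
For $G=\SL_n$ and $Z$ as above, use the Hitchin section as the origin of the
fibers. The {\bf mirror} $\check Z$ is the closure of the union of the $A_y$ for
general $y\in h(Z)$. It is a subintegrable system.
\end{definition}

The dual of a smooth fiber is the corresponding fiber for $\PGL_n$ \cite{HT}, and
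the polarization maps $A_y$ onto the annihilator of $A'_y$. So the fiberwise
Fourier--Mukai transform of $\mathcal O_Z$ is generically supported on the image
of $\check Z$ under the finite map $M_{\SL_n}\to M_{\PGL_n}$. By
Remark \ref{rem:components}, this image is a brane if and only if $\check Z$ is.

\begin{proposition}\label{prop:subint}
On any curve, a brane which meets a smooth fiber is a subintegrable system.
\end{proposition}

\begin{proof}
Let $\dim X=2k$, $Y=h(X)$ and $m=\dim Y$. We argue by induction on $k$.

\step{1} The fibers of $X\to Y$ are generically isotropic, so $m\geq k$. By
induction, each component of $X\setminus X^\circ$ which meets a smooth fiber has
image of dimension less than $k$. Hence there is a small ball $U\subset Y$, with
compact closure, near which $X\to Y$ is a proper submersion of manifolds. Let
$X_U$ be the preimage of $U$ in $X$.

\step{2} We prove $m\leq k$ by estimating the volume of $t\cdot X_U$ for real
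$t\geq1$. On a quaternionic submanifold the Riemannian volume form is a constant
multiple of $\sigma^k\wedge\bar\sigma^k$. Therefore
\[ \Vol(t\cdot X_U)=t^{2k}\Vol(X_U). \]
On $t\cdot X_U$ the eigenvalues of $\phi$ are $O(t)$. By Simpson's estimate, in the
form \cite[Proposition 2.1]{Mo}, we have $\sup_C|\phi|=O(t)$ for the harmonic
metric. The $i$-th component of $dh(\dot E,\dot\phi)$ is $dp_i(\phi)(\dot\phi)$, and
its $L^2$-norm is $O(t^{d_i-1})\|\dot\phi\|$. It follows that the map
\[ t\cdot X_U\to U,\qquad x\mapsto t^{-1}\cdot h(x) \]
has differential of norm $O(t^{-1})$, for a fixed norm on $B$. Its fibers are
compact complex submanifolds, so their volume is cohomological and does not
depend on $t$. The coarea formula gives $\Vol(t\cdot X_U)\geq c\,t^{2m}$ with
$c>0$. Hence $m=k$.

\step{3} Now $X_U\to U$ is a proper Lagrangian fibration. A component $A$ of its
fiber over $y$ is therefore a torus, and so a translate of a $k$-dimensional
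abelian subvariety. Let $v\in B^*$ annihilate $T_yY$, and view $v$ as a vector
field on the Hitchin fiber. Along $A$ it is $\sigma$-orthogonal to $TX$. Since
$TX$ is quaternionic, it is also $\omega_I$-orthogonal to $TX$. Thus
$\iota_v\omega_I$ restricts to zero on $A$, and $v$ is orthogonal to $TA$ for the
polarization. By a dimension count, the annihilator of $T_yY$ is the Lie algebra
of the abelian subvariety complementary to $A$.
\end{proof}

\section{Subvarieties invariant under the quadratic flows}

\subsection{Global generation}

The two lemmas below come from \cite{LL} and \cite{LLS} respectively. We include
the short proofs, since we need these exact forms.

\begin{lemma}\label{lem:cliff}
Let $W$ be a semistable bundle of rank $r$ and slope $m\geq0$, and let $w$ be a
non-zero meromorphic section of $W^*\otimes K$. Then the space
$\{\langle w,\eta\rangle:\eta\in H^0(W\otimes K)\}$ has dimension at least $g-r$.
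\end{lemma}

\begin{proof}
Call this dimension $\delta$, and let $W'\subset W$ be the kernel of $w$. By
Riemann--Roch, $h^0(W'\otimes K)\geq r(g-1+m)-\delta$. The Harder--Narasimhan
factors of $W'\otimes K$ have slope at most $2g-2+m$. Such a factor, of rank $q$,
has at most $q(g+m)$ independent sections. For slopes in $[0,2g-2]$ this is
Clifford's theorem for semistable bundles \cite[Theorem 2.1]{BGN}, and for larger
slopes it is Riemann--Roch. Hence $r(g-1+m)-\delta\leq(r-1)(g+m)$, that is,
$\delta\geq g+m-r$.
\end{proof}

In particular, $W\otimes K$ is generically generated by its sections when $r<g$.
The same is true of a bundle of rank less than $g$ whose Harder--Narasimhan slopes
are all positive, because $H^1(W\otimes K)=0$ for each of its factors $W$.

By Serre duality, $W\otimes K$ fails to be generated at a point $x$ if and only if
$W^*$ has a meromorphic section whose only pole is a simple pole at $x$.

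\begin{lemma}\label{lem:gg}
Let $W$ be a unitary local system of rank $r$ on a closed surface of genus
$g\geq2r+2$. Then $W\otimes K$ is globally generated for all complex structures
outside a proper analytic subset of Teichm\"uller space.
\end{lemma}

\begin{proof}
The set where global generation fails is analytic. Suppose it is everything. Over
some open set we then get holomorphic families of points $x_s\in C_s$ and of
sections $u_s$ of $W^*(x_s)$ with a pole at $x_s$. The Kodaira--Spencer classes
$\mu$ of the family $(C_s,x_s)$ form a hyperplane in $H^1(K^{-1}(-x))$. Represent
them by Beltrami differentials vanishing near $x$.

Differentiating in $s$ gives $\bar\partial\dot u=\mu\,\partial u$, where
$\partial$ is the flat derivative and $\dot u$ has at most a simple pole at $x$.
By Stokes' theorem, $\int_C\mu\langle\partial u,\eta\rangle=0$ for all
$\eta\in H^0(W\otimes K(-x))$. So for these $\eta$ the sections
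$\langle\partial u,\eta\rangle\in H^0(K^2(x))$ lie in a line. For
$\eta\in H^0(W\otimes K)$ they span a space of dimension at most $r+1$. Since
$\partial u\neq0$, Lemma \ref{lem:cliff} gives $g\leq2r+1$, a contradiction.
\end{proof}

\subsection{The structure of invariant subvarieties}

In this subsection $G$ is reductive and the curve is arbitrary.

\begin{proposition}\label{prop:stable}
Let $g>\dim G$, and let $X$ be a $Q$-invariant subvariety. Then the bundle $E$
underlying a general point of $X$ is stable.
\end{proposition}

\begin{proof}
Suppose not. Then $E$ has a reduction to a proper parabolic subgroup, with Lie
algebra $\fp$ and nilradical $\fn$, of one of two kinds. If $E$ is unstable, take
the canonical reduction; all Harder--Narasimhan slopes of $\fn_E$ are then
positive. If $E$ is semistable, take a reduction with $\deg\fn_E=0$; then $\fn_E$
is semistable. In both cases $\deg\fp_E\geq0$, and $\fn_E\otimes K$ is generically
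generated by its sections.

Such reductions are parametrized by countably many varieties over $X$, so one of
these varieties dominates $X$. By generic smoothness, every tangent vector to $X$
at a general point lifts to a deformation of the reduction. Its class in
$H^1(\ad E)$ therefore comes from $H^1(\fp_E)$, and is orthogonal to
$H^0(\fn_E\otimes K)$ under Serre duality. Applying this to $\xi_\mu$ gives
\[ \int_C\mu\langle\phi,\eta\rangle=0\qquad
\text{for all $\mu$ and all $\eta\in H^0(\fn_E\otimes K)$.} \]
Hence the quadratic differential $\langle\phi,\eta\rangle$ is zero. As these
$\eta$ generically generate $\fn_E\otimes K$, the field $\phi$ takes values in
$\fn_E^\perp=\fp_E$. Since $\deg\fp_E\geq0$, this contradicts the stability of
$(E,\phi)$.
\end{proof}

Suppose in addition that $X$ is closed and $\C^*$-invariant. Then
$F=X\cap\Bun$ is the image of $X\cap T^*\!\Bun$ under the projection to $\Bun$. In
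particular $F$ is non-empty and irreducible.

\begin{proposition}\label{prop:core}
Let $g>\dim G$, and let $X$ be a closed, $\C^*$-invariant and $Q$-invariant
subvariety of dimension $2k$. Assume that
\begin{enumerate}
\item[(i)] $\sigma$ is non-degenerate at the general point of $X$;
\item[(ii)] $\dim F\leq k$;
\item[(iii)] $\ad E\otimes K$ is globally generated for general $E\in F$.
\end{enumerate}
Let $E\in F$ be very general, and let $L$ be the Zariski closure of its unitary
monodromy. Then there is an $L$-invariant ideal $\fu\subset\fl=\operatorname{Lie}L$
with the following property. A branch of $X$ at $(E,0)$ is smooth, its fiber over
$E$ is $H^0(\fu_E\otimes K)$, and its tangent space is
$H^1(\fu_E)\oplus H^0(\fu_E\otimes K)$.
\end{proposition}

\begin{proof}
Pass to an \'etale chart of $\Bun$ carrying a universal bundle, and replace $X$ by
an irreducible component of its preimage in the cotangent bundle of the chart. Let
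$E\in F$ be general and put $W=\ad E$. Inside $T^*_E\Bun=H^0(W\otimes K)$ consider
the fiber $X_E$ of $X$, its linear span $U$, and the conormal space $N$ of $F$.

\step{1} The restriction of $\sigma$ to $X$ is the pull-back of the canonical form
under the natural map $X\to T^*F$. By (i), this map is an immersion at the general
point. By (ii), $\dim F=k$ and the map is dominant. Hence $\dim X_E=k$, and $X_E$
dominates $T_E^*F=H^0(W\otimes K)/N$. It follows that
\begin{equation}\label{eq:sum}
U+N=H^0(W\otimes K).
\end{equation}

\step{2} By $Q$-invariance, $[\mu\phi]\in T_EF$ for all $\phi\in X_E$ and all
$\mu$. Thus $\int_C\mu\langle\phi,\eta\rangle=0$ for $\eta\in N$. Since $\mu$ is
arbitrary and the condition is linear in $\phi$, we obtain
\begin{equation}\label{eq:orth}
\langle\phi,\eta\rangle=0\ \text{ in } H^0(K^2)
\qquad\text{for all }\phi\in U,\ \eta\in N .
\end{equation}

Let $\mathcal U\otimes K$ and $\mathcal N\otimes K$ be the saturated subbundles of
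$W\otimes K$ generically generated by $U$ and $N$. By \eqref{eq:orth} they are
orthogonal, so their ranks add up to at most the rank of $W$. By \eqref{eq:sum}
and (iii), they span $W\otimes K$ at every point. Therefore
$W=\mathcal U\oplus\mathcal N$. Using \eqref{eq:sum} again,
\[ U=H^0(\mathcal U\otimes K),\qquad N=H^0(\mathcal N\otimes K),\qquad
T_EF=H^1(\mathcal U). \]
So $\dim U=k$ and $X_E=U$. Over an open subset of $F$, the variety $X$ is thus a
vector bundle with fibers $U$. A direct summand of a unitary flat bundle is flat.
Hence $\mathcal U=\fu_E$ for an $L$-invariant subspace $\fu\subset\g$.

\step{3} It remains to prove $\fu\subset\fl$. As $L$ is reductive, it is the
stabilizer of a vector $v$ in some representation $V$ of $G$. This vector is a
flat section of $V_E$. There are countably many representations and $E$ is very
general, so $h^0(V_E)$ is constant on $F$ near $E$. Therefore $v$ deforms in all
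directions tangent to $F$. In other words, the flat map
\[ \fu_E\to V_E,\qquad u\mapsto u\cdot v \]
induces zero on $H^1$. Its image $\mathcal I$ is a direct summand of both bundles,
so $H^1(\mathcal I)=0$. Since $\deg\mathcal I=0$ and $g\geq2$, this forces
$\mathcal I=0$. Hence $\fu\subset\fl$, and being $L$-invariant it is an ideal.
\end{proof}

\section{Branes on a general curve}

\subsection{Branes meeting a smooth fiber: the main theorem}

In this subsection $G$ is semisimple. A curve is {\bf very general} if its moduli
point lies on no proper subvariety of the moduli space defined over
$\overline\Q$.

\begin{lemma}\label{lem:var}
Let $C_s$ be a family of curves over a disc, with Kodaira--Spencer class $\mu$ at
$s=0$. Let $A_s\subset M^{sm}(C_s)$ be a holomorphic family of compact
submanifolds with $\theta|_{A_s}=0$ for all $s$. Then $\iota_{\xi_\mu}\Theta$
restricts to zero in $H^1(A_0,\mathcal O)$.
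\end{lemma}

\begin{proof}
Let $\mathcal C$ and $\mathcal A$ be the total spaces of the two families. On their
fiber product we have the universal adjoint bundle $\mathcal W$, a Chern curvature
$R$, and the relative Higgs field $\Phi$. Choose a smooth $(1,0)$-lift of
$\partial/\partial s$ to $\mathcal C$, written locally as
$\partial_s+\nu\,\partial_z$. Then $\bar\partial\nu$ represents $\mu$ on $C_0$.
Extend $\Phi=\phi\,dz$ to the $(1,0)$-form $\tilde\Phi=\phi\,(dz-\nu\,ds)$, and
integrate along the curves:
\[ \tilde\theta=\int_{C_s}\langle\tilde\Phi\wedge R\rangle . \]
This is a $(1,0)$-form on $\mathcal A$. Its restriction to $A_s$ is a constant
multiple of $\theta$, because $R$ contracted with a tangent vector represents the
corresponding deformation of the bundle. So $\tilde\theta=f\,ds$ for a smooth
function $f$. We have $\bar\partial R=0$ and
$\bar\partial\tilde\Phi=-\phi\,\bar\partial\nu\wedge ds$. Comparing the two
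expressions for $\bar\partial\tilde\theta$ gives
\[ \int_{C_0}\langle\mu\Phi\wedge R\rangle=\pm\,\bar\partial f
\qquad\text{on } A_0. \]

On the other hand,
$\iota_{\xi_\mu}\Theta=2\int_{C_0}\langle\iota_{\xi_\mu}R\wedge R\rangle$. The form
$\iota_{\xi_\mu}R$ represents, in $H^1(C_0\times A_0,\mathcal W)$, the first-order
deformation of the universal bundle along $\xi_\mu$. By the description of
$\xi_\mu$, this class is $\pm[\mu\Phi]$. The lemma follows.
\end{proof}

\begin{proposition}\label{prop:Qinv}
Let $C$ be a very general curve of genus $g\geq2$, and let $Y\subset B$ be special.
For general $y\in Y$, all the fields $\xi_\mu$ are tangent to $A_y$. In particular
every subintegrable system is $Q$-invariant.
\end{proposition}

\begin{proof}
Let $A'$ be a translate of $A'_y$ in the fiber. The curve, the variety $A'$ and the
family of Higgs bundles over it are defined over a finitely generated field.
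Spread them out over a smooth $\overline\Q$-variety $S$, so that the given data
lie over a generic point of $S$. After shrinking $S$, the identity
\eqref{eq:theta} holds in the whole family.

As $C$ is very general, $S$ dominates the moduli space of curves. So its
Kodaira--Spencer map is onto at the generic point, and Lemma \ref{lem:var} applies
to every $\mu$. On the fiber, $\xi_\mu$ is a constant vector field. The lemma says
that it is orthogonal to $A'_y$ for the polarization.
\end{proof}

\begin{corollary}\label{cor:ranktwo}
Let $C$ be a very general curve of genus $g\geq2$, and $Z$ an irreducible
$\C^*$-invariant Lagrangian subvariety meeting a smooth fiber. Then the map
$Z\to H^0(K^2)$ given by $\langle\phi,\phi\rangle$ is dominant. For $G=\SL_2$, the
map $Z\to B$ is generically finite.
\end{corollary}

\begin{proof}
If $dQ_\mu$ vanishes on $T_yY$, then $\xi_\mu$ is tangent to both $A'_y$ and $A_y$.
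Hence $\xi_\mu=0$ and $\mu=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Remark \ref{rem:components} shows that (c) implies (a). Claim \ref{cl:nilp} and
Proposition \ref{prop:subint} show that (a) implies (b). Assume (b), and put
$\dim X=2k$ and $r=\dim G$.

\step{1} By Proposition \ref{prop:Qinv}, $X$ is $Q$-invariant. This is the only
place where we use that $C$ is very general. By Proposition \ref{prop:stable}, a
general point $(E,\phi)\in X$ has $E$ stable. Conditions (i) and (ii) of
Proposition \ref{prop:core} hold, since $F\subset X\cap h^{-1}(0)$.

\step{2} We check condition (iii). Put $W=\ad E$, and suppose that $W\otimes K$ is
not globally generated. Then there are a point $x\in C$ and a non-zero section
$u\in H^0(W(x))$. They can be chosen to vary algebraically over a variety which is
\'etale over $X$.

The condition that $x$ be stationary along $\xi_\mu$ defines a subspace of
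codimension at most one in $H^1(K^{-1})$. For $\mu$ in this subspace the section
$u$ deforms along $\xi_\mu$ with $x$ fixed. So $\mu[\phi,u]$ is zero in
$H^1(W(x))$. By Serre duality, the quadratic differentials
\[ \langle[\phi,u],\eta\rangle,\qquad \eta\in H^0(W\otimes K(-x)), \]
lie in a line. For $\eta\in H^0(W\otimes K)$ the same expressions span a space of
dimension at most $r+1$. As $g\geq2r+2$, Lemma \ref{lem:cliff} gives
$[\phi,u]=0$. By Claim \ref{cl:regular}, $u$ is then a section of
$\bigoplus_iK^{1-d_i}(x)$. All $d_i$ are at least $2$, so $u=0$. This contradiction
proves (iii).

\step{3} Let $(E,\phi)\in X$ be very general, and take $L$ and $\fu$ from
Proposition \ref{prop:core}, so that $\phi\in H^0(\fu_E\otimes K)$. The centralizer
of $\fu$ in $\g$ defines a flat subbundle of $\ad E$ which commutes with $\phi$. By
Claim \ref{cl:regular} it embeds in a sum of negative line bundles, so it is zero.
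Since $\fu$ is an ideal in the reductive algebra $\fl$, we conclude that $\fu=\fl$
and that $\fl$ is semisimple.

Thus $(E,\phi)$ lies in the image of a component of $M_L$ of dimension
$(2g-2)\dim L=2k$. There are countably many conjugacy classes of reductive
subgroups of $G$, and the images of these components are closed. So $X$ is
contained in one such image, and is equal to it by dimension. This proves (c).

\step{4} Now let $G=\SL_n$. The bundle $\fl_E\otimes K$ is globally generated, and
its general section $\phi$ has a smooth spectral curve. Let $\ft\subset\fl$ be a
Cartan subalgebra. The spectral curve is reduced, so the weights of $\ft$ on
$\C^n$ are distinct.

Take two weights $\chi\neq\chi'$. The product of the conjugates of $\chi-\chi'$
under the normalizer of $\ft$ in $L$ extends to an $L$-invariant polynomial on
$\fl$. Its value on $\phi$ is a section of a positive power of $K$, so it vanishes
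at some $x\in C$. A general section of a globally generated bundle on a curve
avoids any given invariant cone of codimension two. Hence the semisimple part of
$\phi(x)$ is conjugate to a point of the hyperplane $\chi=\chi'$ in $\ft$ which
lies on no other root hyperplane.

The local monodromy of the eigenvalues around $x$ therefore lies in a subgroup of
the Weyl group which is trivial or generated by one reflection $s_\alpha$. The
sheets $\chi$ and $\chi'$ meet over $x$, and a smooth curve has only one branch at
each point. So $\chi'=s_\alpha\chi$.

It follows that the weights form a single Weyl orbit. The representation $\C^n$ is
thus irreducible and minuscule, and the difference of any two distinct weights is a
root. The orbit of the highest weight line is then open in $\mathbb P^{n-1}$, and
it is also closed. So the identity component $L^\circ$ is transitive on
$\mathbb P^{n-1}$, and hence is $\SL_n$ or a conjugate of $\Sp_n$ \cite{On}.

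The normalizer of $\Sp_n$ in $\SL_n$ is generated by $\Sp_n$ and the scalars. Since
$H_1(C,\mathbb Z)$ is free, a representation of $\Gamma$ into this normalizer is a
symplectic one twisted by a character of order dividing $n$. The spaces
$M_{\SL_n}$ and $M_{\Sp_n}$ are irreducible, so $X$ is as stated. The converse is
clear.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lagr}]
If $\check Z$ is a brane, Theorem \ref{thm:main} determines $h(Z)=h(\check Z)$.
Conversely, let $h(Z)$ be the Hitchin base of $H=\SL_n$ or $\Sp_n$. By
Proposition \ref{prop:subint}, the image of $M_H$ is a subintegrable system over
$h(Z)$. It contains the Hitchin section over $h(Z)$, so it contains $\check Z$.
Both are irreducible of the same dimension, so they coincide.
\end{proof}

\subsection{Branes which persist when the curve varies}

\begin{proof}[Proof of Theorem \ref{thm:betti}]
Let $S$ be the set of points of Teichm\"uller space for which $X$ is a brane. By
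Remark \ref{rem:components} we may replace $G$ by a Levi subgroup and assume that
$X$ contains an irreducible representation. The set $X^\circ$ and the form
$\omega_I$ do not depend on the complex structure. Neither does the
$\omega_I$-orthogonal complement $\mathcal T$ of $TX^\circ$.

\step{1} For $s\in S$ the circle action preserves $X$, so $d\mathcal E_s$ vanishes
on $\mathcal T$. Let $S'\supset S$ be the closed set of all $s$ for which
$d\mathcal E_s|_{\mathcal T}=0$. A smooth function which vanishes on $S'$ has zero
derivative at every Lebesgue density point of $S'$. Hence, for almost all
$s\in S$, we have $d(\operatorname{Re}Q_\mu)|_{\mathcal T}=0$ for all $\mu$.
Replacing $\mu$ by $\sqrt{-1}\,\mu$, we get $dQ_\mu|_{\mathcal T}=0$. Since
$TX^\circ$ is quaternionic, $\mathcal T$ is also its $\sigma$-orthogonal
complement. So $X$ is $Q$-invariant for almost all $s\in S$.

\step{2} Apply Proposition \ref{prop:stable} for one such $s$. It shows that $X$
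contains an irreducible unitary representation $\rho_0$. By Lemma \ref{lem:gg} we
can now choose $s\in S$ so that $X$ is $Q$-invariant and $\ad\rho_0\otimes K$ is
globally generated. Global generation is an open condition on the irreducible
variety $F$, so condition (iii) of Proposition \ref{prop:core} holds. Condition
(i) is clear, and (ii) follows from Claim \ref{cl:nilp}.

We obtain a unitary representation $\rho\in X$ with Zariski closure $L$, an ideal
$\fu\subset\fl$, and a smooth branch $X_\rho$ of $X$ at $\rho$. Its tangent space
$H^1(\fu_E)\oplus H^0(\fu_E\otimes K)$ is preserved by $J$. At a unitary point, $J$
exchanges $H^{0,1}$ and $H^{1,0}$ by means of the conjugation of $\g$ with respect
to the compact form. Hence $\fu$ is preserved by this conjugation, and
$T_\rho X_\rho=H^1(\Gamma,\fu)$.

\step{3} Write $\fl=\fl_1\oplus\fl_2\oplus\fz$. Here $\fz$ is the center, $\fl_1$
and $\fl_2$ are $L$-invariant semisimple ideals, and $\fu=\fl_1\oplus\fu_0$ with
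$\fu_0\subset\fz$. The group $L$ maps with finite kernel to the product of its
three quotients with Lie algebras $\fl_1$, $\fl_2$ and $\fz$. So near $\rho$ the
space $M_L$ is a product of three hyperk\"ahler factors, and the third one is the
flat space $H^1(\Gamma,\fz)$.

Let $\Lambda$ be the product of the first factor, a point, and the quaternionic
subspace $H^1(\Gamma,\fu_0)$. Both $\Lambda$ and $X_\rho$ are quaternionic
submanifolds of an orbifold chart of $M^s$, and so both are totally geodesic. They
have the same tangent space at $\rho$. Therefore $X_\rho=\Lambda$ as germs.

\step{4} Let $T$ be the smallest subtorus of the center of $L^\circ$ whose Lie
algebra $\ft$ contains $\fu_0$. Thus $\ft$ is spanned by the Galois conjugates of
$\fu_0$. Let $H$ be the connected normal subgroup of $L$ with Lie algebra
$\fl_1\oplus\ft$.

The algebraic group of cocycles $Z^1(\Gamma,T)$ acts by multiplication on the
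representations $\Gamma\to L$ which agree with $\rho$ modulo $L^\circ$. The action
of $\exp Z^1(\Gamma,\fu_0)$ preserves the germ $\Lambda$. This subgroup is Zariski
dense in the identity component of $Z^1(\Gamma,T)$. Indeed, $\Gamma$ acts on $\fz$
through a finite group, so the Galois conjugates of $Z^1(\Gamma,\fu_0)$ span
$Z^1(\Gamma,\ft)$.

Since $X$ is algebraic in the character variety, it therefore contains the image
of the germ at $\rho$ of the fiber of $M_L\to M_{L/H}$. This germ has dimension
\[ \dim H^1(\Gamma,\fl_1\oplus\ft)\ \geq\ \dim H^1(\Gamma,\fu)=\dim X. \]
Hence $X$ is the image of a component of that fiber.
\end{proof}

\section{Examples}\label{sec:examples}

We first construct a Lagrangian subvariety whose mirror is not a brane. Let
$G=\SL_6$, and let $C$ be any curve of genus $g\geq2$. Let $Y\subset B$ be the set
of spectral curves
\[ S:\quad \lambda^2(\lambda^2-a)^2=b,\qquad a\in H^0(K^2),\ b\in H^0(K^6). \]
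These are the $G_2$ spectral curves studied by Hitchin \cite{HG2}, although $G_2$
is not a subgroup of $\SL_6$. The general one is smooth by Bertini's theorem, and
$\dim Y=14(g-1)$.

The function $z=\lambda(\lambda^2-a)$ maps $S$ with degree three onto the double
cover $C'=\{z^2=b\}$ of $C$. Let $V\subset H^1(S,\Q)$ be the sub-Hodge structure of
classes which are anti-invariant under $\lambda\mapsto-\lambda$ and have zero
push-forward to $C'$. The curve $S$ has genus $1+36(g-1)$, and each of the two
involutions has $12(g-1)$ fixed points. So the spaces of anti-invariant
holomorphic forms on $S$ and on $C'$ have dimensions $21(g-1)$ and $7(g-1)$. This
gives $\dim V^{1,0}=14(g-1)$.

A tangent vector to $Y$ corresponds to the holomorphic form $\dot\lambda$ on $S$.
This form is anti-invariant. Its push-forward to $C'$ vanishes, because the three
roots of $\lambda^3-a\lambda-z$ add up to zero. Comparing dimensions, we find
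$T_yY=V^{1,0}$. Since $V$ is rational, $Y$ is special.

Let $Z$ be the closure of the union of the tori $A'_y$ passing through the Hitchin
section. In action-angle coordinates it is the image of the conormal bundle of
$Y$. So $Z$ is a $\C^*$-invariant Lagrangian subvariety with $h(Z)=Y$.

\begin{proposition}
On every curve of genus $g\geq72$, the mirror of this Lagrangian subvariety is not
a BBB brane.
\end{proposition}

\begin{proof}
The data $(a,b)$, and with them the tori $A'_y$, deform along every deformation of
$C$. By Lemma \ref{lem:var}, $\check Z$ is $Q$-invariant. The proof of
Theorem \ref{thm:main} therefore applies to $\check Z$ with no genericity
assumption. If $\check Z$ were a brane, $Y$ would be the Hitchin base of $\SL_6$ or
of $\Sp_6$. These have dimensions $35(g-1)$ and $21(g-1)$.
\end{proof}

So the description of the duality by the Fourier--Mukai transform, with Hitchin's
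metric, cannot apply to all $\C^*$-invariant Lagrangian subvarieties meeting a
smooth fiber. We do not claim that this $Z$ is smooth, or that it carries a brane
in the physical sense.

\medskip

Next, the curve has to be general. If $C\to C_1$ is a non-trivial unramified
covering, the pull-back of $M_{\SL_2}(C_1)$ is a proper brane which meets a smooth
fiber. It is not on the list of Theorem \ref{thm:main}.

Corollary \ref{cor:ranktwo} fails for a dense set of curves. Let $q$ be a quadratic
differential with simple zeros, such that the periods of $\lambda=\sqrt q$ lie in
$\Q(\sqrt{-1})$. Such pairs $(C,q)$ are dense, because the periods are local
coordinates on the space of all pairs. The classes of $\operatorname{Re}\lambda$
and $\operatorname{Im}\lambda$ span a rational sub-Hodge structure, so the line
$\C q$ is special. The conormal construction above gives a Lagrangian subvariety of
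$M_{\SL_2}$ whose image is this line. Thus the square-tiled surfaces of
Teichm\"uller theory give non-trivial instances of the theorem of Kamenova and
Verbitsky in the Hitchin system.

\medskip

Finally, Theorem \ref{thm:betti} needs some lower bound on the genus in terms of
$G$. In every genus $g\geq2$, the Kodaira--Parshin construction gives non-unitary
representations of large rank which underlie a variation of Hodge structure for
every complex structure; see \cite{LL,LLS}. Such a point of the character variety
is a brane for every curve, whereas the zero-dimensional branes of
Theorem \ref{thm:betti} are unitary.

\end{document}
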